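\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ee}{\varepsilon}
\newcommand{\fff}{\mathcal{F}}
\newcommand{\stra}{\mathfrak{A}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\lp}{\mathrm{L}}
\newcommand{\rp}{\mathrm{R}}
\newcommand{\meg}{\geqslant}
\newcommand{\mik}{\leqslant}
\newcommand{\con}{\smallfrown}

\begin{document}

\title{A density theorem for the finite subsets of $\aleph_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that Fremlin's Problem DU has a positive answer at every cardinal $\kappa\meg\aleph_6$. The known positive answers for arbitrary families relied on large cardinals.

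More precisely, let $\ee>0$ and let $\fff$ be a hereditary family of finite subsets of $\aleph_6$ such that every finite set $I\subseteq\aleph_6$ contains a member of $\fff$ with at least $\ee|I|$ elements. We show that there is an infinite set all of whose finite subsets belong to $\fff$. Under the generalized continuum hypothesis $\aleph_4$ suffices. If $\aleph_6$ is replaced by a suitable larger cardinal, then such sets can be found, again in ZFC, of any prescribed cardinality.
\end{abstract}

\maketitle


\section{Introduction}

\subsection{Statement of the problem and the main result}

A density hypothesis in Ramsey Theory normally produces finite configurations. Among the few exceptions are the density Halpern--L\"{a}uchli Theorem of P. Dodos, V. Kanellopoulos and N. Karagiannis \cite{DKK} and the density Carlson--Simpson Theorem \cite{DKT}, whose conclusions are infinite. Both exploit the structure of the ambient set, a product of trees in the first case and a set of words in the second. This paper concerns the corresponding question for a set with no structure at all. There, the only resource is the size of the set.

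Let $X$ be a set and $0<\ee\mik 1$. A family $\fff$ of finite subsets of $X$ is \textit{hereditary} if it contains all subsets of its members. It is \textit{$\ee$-filling over $X$} if it is hereditary and every finite $I\subseteq X$ has a subset $J\in\fff$ with $|J|\meg\ee|I|$. A set $H\subseteq X$ is \textit{homogeneous} for $\fff$ if all its finite subsets belong to $\fff$. D. H. Fremlin \cite{Fr} writes $P(\kappa,\lambda)$ for the statement that every $\frac12$-filling family over $\kappa$ has a homogeneous set of cardinality $\lambda$. His Problem DU asks for which cardinals $P(\kappa,\lambda)$ is true. The basic case is $\lambda=\aleph_0$. A hereditary family without infinite homogeneous sets is the same thing as a hereditary family which is compact in $2^X$, and in this form the problem is of interest in Banach Space Theory and in vector integration (see \cite{APR,DK}).

The Schreier family, consisting of all $F\subseteq\omega$ with $|F|\mik\min F+1$, shows that $P(\aleph_0,\aleph_0)$ fails. The known positive results are of two kinds. The first kind uses large cardinals. It is immediate that $\kappa\to(\lambda)^{<\omega}_2$ implies $P(\kappa,\lambda)$, and Fremlin \cite[Corollary 6D]{Fr} obtained the consistency of $P(\mathfrak{c},\aleph_0)$ from large cardinal hypotheses. The second kind restricts the family: Dodos and Kanellopoulos \cite{DK} proved that every $C$-measurable $\ee$-filling family over the Cantor set has a perfect homogeneous set. Further partial results are in \cite{DP}. To our knowledge, no cardinal had been shown in ZFC to satisfy $P(\kappa,\aleph_0)$, and M. D\v{z}amonja \cite{Dz} raised the issue of whether large cardinals are unavoidable in Problem DU. They are indeed unavoidable for a closely related statement. J. Lopez-Abad and S. Todorcevic \cite{LT} showed that every cardinal below the first $\omega$-Erd\H{o}s cardinal carries a compact hereditary family having arbitrarily large members inside every infinite set.

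We show that, once the density is linear, no large cardinal is needed. All results of this paper are theorems of ZFC.

\begin{thm} \label{t1}
For every $0<\ee\mik 1$, every $\ee$-filling family over a set of cardinality at least $\aleph_6$ has an infinite homogeneous set.
\end{thm}

In particular, $P(\mathfrak{c},\aleph_0)$ holds whenever $\mathfrak{c}\meg\aleph_6$, so its consistency follows from that of ZFC alone. Theorem \ref{t1} is the countable case of a more general result. For an infinite cardinal $\lambda$ let $\lambda^{+n}$ be its $n$-th successor, and put
\begin{equation} \label{e1}
\lambda^*=\min\big\{\lambda^{+3},(2^\lambda)^+\big\} \ \text{ and } \ \lambda^{**}=(\lambda^*)^*.
\end{equation}
Thus $\lambda^{**}\mik\lambda^{+6}$, and $\lambda^{**}=\lambda^{+4}$ under the generalized continuum hypothesis.

\begin{thm} \label{t2}
Suppose that either $\lambda=\aleph_0$, or $\lambda=\mu^+$ for an infinite cardinal $\mu$ with $\mu^{\aleph_0}=\mu$. Then for every $0<\ee\mik 1$, every $\ee$-filling family over $\lambda^{**}$ has a homogeneous set of cardinality $\lambda$.
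\end{thm}

Hence, for every infinite $\lambda$, the statement $P(\kappa,\lambda)$ is true for all $\kappa\meg(\lambda^{\aleph_0})^{+7}$.

Behind these results lies a partition theorem for arbitrary colorings of finite sequences. Below the first $\omega$-Erd\H{o}s cardinal such a coloring need not have an infinite set of indiscernibles. We find instead an infinite set each of whose finite subsets has a regular system of copies of the same color, with any prescribed degrees.

\begin{thm} \label{t3}
Let $\lambda$ be an infinite cardinal, let $\kappa=\lambda^{**}$, and let $c:\kappa^{<\omega}\to\lambda$ be a coloring of the finite sequences in $\kappa$. Then there is a sequence $(x_\xi)_{\xi<\lambda}$ of distinct elements of $\kappa$ with the following property. For every $h\meg 1$, all $\xi_1<\dots<\xi_h<\lambda$ and all positive integers $t_1,\dots,t_h$ there are a nonempty finite set $Z$ and maps $y_1,\dots,y_h:Z\to\kappa$ such that
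\begin{enumerate}
\item[(a)] the ranges of $y_1,\dots,y_h$ are pairwise disjoint,
\item[(b)] the map $y_i$ takes each of its values exactly $t_i$ times, for $1\mik i\mik h$, and
\item[(c)] $c\big(y_1(z),\dots,y_h(z)\big)=c(x_{\xi_1},\dots,x_{\xi_h})$ for every $z\in Z$.
\end{enumerate}
\end{thm}

\subsection{Outline of the argument}

The filling property refers to the counting measure. If it held for arbitrary weights, then a classical lemma of V. Pt\'{a}k \cite{Pt} would give an infinite homogeneous set. Theorem \ref{t3} supplies the weights. The range of $y_i$ has cardinality $|Z|/t_i$, so the counting measure on the union of the ranges is an average of copies of the measure giving weight $1/t_i$ to $x_{\xi_i}$.

The configuration in Theorem \ref{t3} is built from a finite tree with $h$ levels. An element $z$ of $Z$ attaches to each node a pointer, which selects a path through the tree. We want $y_i(z)$ to remember all of $z$ except the pointer at the node of rank $i$ on this path. A recursive construction does not give this directly, since a point chosen at a node can depend only on the pointers at nodes treated earlier. We therefore work in a product of two cardinals. In the first coordinate we traverse the tree from left to right, and in the second from right to left. Together, the two coordinates recover every pointer except the desired one. Each traversal is carried out by a reflection argument, which requires that many ordinals have the same trace on a fixed elementary submodel. This costs at most three successor steps for each coordinate, which accounts for the number $6$.

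Several ingredients have antecedents. The reflection property we use is a form of the heir relation of model theory \cite{LP}, and its use for $h=2$ is in the spirit of the Erd\H{o}s--Hajnal theorem on complete bipartite subgraphs \cite{EH}. To obtain it without assumptions on cardinal arithmetic we adapt S. Shelah's construction of partial squares \cite{Sh}. The configuration resembles the partite amalgamation of J. Ne\v{s}et\v{r}il and V. R\"{o}dl \cite{NR}. The idea of playing two opposite orders against each other appears in incidence constructions for axis-parallel rectangles (see \cite{BCSTT}).

\subsection{Organization of the paper}

Notation and the finite trees are introduced in \S 2. The submodels are constructed in \S 3, and \S 4 contains the reflection argument for one coordinate. We combine the two coordinates and prove Theorem \ref{t3} in \S 5. Theorems \ref{t1} and \ref{t2} are deduced in \S 6. Finally, \S 7 gives an application to Banach spaces and discusses the hypotheses.


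\section{Background material}

For a positive integer $t$ we write $[t]=\{1,\dots,t\}$. The concatenation of finite sequences $p$ and $q$ is denoted by $p^{\con}q$, and the image of a set $A$ under a map $e$ by $e[A]$. We use the standard facts on clubs and stationary sets, including Fodor's lemma; see \cite{Je}.

\subsection{Structures}

By a \textit{structure on a cardinal $\theta$} we mean a first-order structure $\stra$ with universe $\theta$ whose language includes the usual ordering of the ordinals. A subset of $\theta^n$ is \textit{definable over} $M\subseteq\theta$ if it is definable in $\stra$ with parameters from $M$. We fix Skolem functions for $\stra$ and denote by $\cl(Y)$ the Skolem hull of $Y\subseteq\theta$. It is an elementary submodel of $\stra$. If the language has cardinality at most $\lambda$, where $\lambda$ is infinite, then $|\cl(Y)|\mik|Y|+\lambda$.

\subsection{Trees and selectors}

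In the rest of this section, and in \S 4, we fix positive integers $h$ and $t_1,\dots,t_h$.

For $0\mik j\mik h$ we define a finite tree $T_j$ of sequences. The tree $T_0$ has no nodes. For $j\meg 1$, the nodes of $T_j$ are the empty sequence $\varnothing$, called the \textit{root}, and the sequences $k^{\con}p$ with $k\in[t_j]$ and $p\in T_{j-1}$. The \textit{rank} of a node of $T_j$ of length $\ell$ is $j-\ell$. So the ranks range from $1$ to $j$, and a node of rank $i\meg 2$ has $t_i$ immediate successors.

A \textit{selector} on $T_j$ is a map $z$ which assigns to every node $p$ of rank $i$ an element $z(p)$ of $[t_i]$. The set of all selectors on $T_j$ is denoted by $Z_j$. In particular, $Z_0$ consists of the empty map. If $j\meg 1$, then a selector $z\in Z_j$ is determined by $z(\varnothing)$ and the selectors $z^1,\dots,z^{t_j}\in Z_{j-1}$ given by $z^k(p)=z(k^{\con}p)$.

The \textit{path} of $z\in Z_j$ is the sequence of nodes defined by
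\begin{equation} \label{e2}
p_j(z)=\varnothing \ \text{ and } \ p_{i-1}(z)=p_i(z)^{\con}z\big(p_i(z)\big) \ \text{ for } 2\mik i\mik j.
\end{equation}
The node $p_i(z)$ has rank $i$. If $k=z(\varnothing)$, then $p_i(z)=k^{\con}p_i(z^k)$ for $1\mik i<j$.

\subsection{Left and right positions}

For $p,q\in T_j$ we write $q<_{\lp}p$ if either $q$ properly extends $p$, or $q$ has the smaller entry at the first place where both are defined and differ. This is the Kleene--Brouwer ordering. The relation $<_{\rp}$ is defined in the same way, with ``larger" in place of ``smaller". For $p\in T_j$ and $z\in Z_j$ we put
\begin{equation} \label{e3}
\lp(p,z)=\big(p,\, z\upharpoonright\{q:q<_{\lp}p\}\big) \ \text{ and } \ \rp(p,z)=\big(p,\, z\upharpoonright\{q:q<_{\rp}p\}\big).
\end{equation}
Pairs of these forms are called, respectively, \textit{left positions} and \textit{right positions} of $T_j$. We abbreviate $\lp_i(z)=\lp\big(p_i(z),z\big)$ and $\rp_i(z)=\rp\big(p_i(z),z\big)$.

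\begin{fact} \label{f4}
Let $z,z'\in Z_h$ and $i,i'\in[h]$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\lp_i(z)=\lp_{i'}(z')$ and $\rp_i(z)=\rp_{i'}(z')$.
\item[(b)] $i=i'$, and $z(q)=z'(q)$ for every node $q\neq p_i(z)$.
\end{enumerate}
\end{fact}
\begin{proof}
Set $p=p_i(z)$ and assume (a). Then $p_{i'}(z')=p$, and comparing ranks gives $i=i'$. Let $q\neq p$. If $q$ is an initial segment of $p$, then by \eqref{e2} both $z(q)$ and $z'(q)$ equal the entry of $p$ which follows $q$. Otherwise $q<_{\lp}p$ or $q<_{\rp}p$, and $z(q)=z'(q)$ by (a).

Now assume (b). The selectors $z$ and $z'$ agree on the proper initial segments of $p$, so $p_i(z')=p$. Since neither $p<_{\lp}p$ nor $p<_{\rp}p$, we obtain (a).
\end{proof}


\section{Reflecting pairs}

The following notion isolates the set-theoretic input of the proof.

\begin{defn} \label{d5}
Let $\stra$ be a structure on a regular uncountable cardinal $\theta$. A \emph{reflecting pair} for $\stra$ is a pair $(M,S)$, where $M$ is an elementary submodel of $\stra$ and $S\subseteq\theta$ has cardinality $\theta$, such that every $\delta\in S$ satisfies the following.
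\begin{enumerate}
\item[(R1)] $M\subseteq\delta$.
\item[(R2)] If $A\subseteq\theta^n\times\theta$ is definable over $M$ and $(u,\delta)\in A$ for some $u\in\delta^n$, then $(u,\delta)\in A$ for some $u\in M^n$.
\end{enumerate}
\end{defn}

\begin{prop} \label{p6}
Let $\lambda$ be an infinite cardinal. Every structure on $\lambda^*$ whose language has cardinality at most $\lambda$ has a reflecting pair.
\end{prop}
\begin{proof}
Let $\theta=\lambda^*$, which is a regular cardinal greater than $\lambda^+$, and let $\stra$ be the given structure. Say that a set $M\subseteq\delta$ is \textit{closed below} $\delta$ if
\begin{equation} \label{e4}
\cl\big(M\cup\{\delta\}\big)\cap\delta=M.
\end{equation}
It suffices to find a set $M$ of cardinality at most $\lambda$ which is closed below every element of a set $S$ of cardinality $\theta$. Indeed, (R1) is then clear. The set $\cl(M)$ is bounded by some $\delta\in S$, so \eqref{e4} gives $\cl(M)=M$, and $M$ is an elementary submodel. In the situation of (R2), the elementary submodel $\cl(M\cup\{\delta\})$ contains a witness $u\in\delta^n$, and $u\in M^n$ by \eqref{e4}.

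Let $\mu=\lambda^+$ and let $E$ be the stationary set of all $\delta<\theta$ of cofinality $\mu$. For $\delta\in E$, every subset of $\delta$ of cardinality at most $\lambda$ is bounded in $\delta$.
\medskip

\noindent\textit{Case 1: $\theta=(2^\lambda)^+$.} For $\delta\in E$ the set $M_\delta=\cl(\{\delta\})\cap\delta$ has cardinality at most $\lambda$ and is closed below $\delta$. By Fodor's lemma there is $\gamma<\theta$ such that $M_\delta\subseteq\gamma$ for stationarily many $\delta\in E$. The ordinal $\gamma$ has at most $(2^\lambda)^\lambda=2^\lambda$ subsets of cardinality at most $\lambda$. Hence $\theta$ many of the sets $M_\delta$ coincide.
\medskip

\noindent\textit{Case 2: $\theta=\lambda^{+3}$.} Let $\nu=\mu^+$, so that $\theta=\nu^+$. Fix bijections $e_\alpha:\nu\to\alpha$ for $\nu\mik\alpha<\theta$, and $g_\rho:\mu\to\rho$ for $\mu\mik\rho<\nu$.

Let $\delta\in E$ with $\delta>\nu$, and choose a cofinal set $Q\subseteq\delta\setminus\nu$ of cardinality $\mu$. The sets $e_\delta[i]$, for $i<\nu$, form a continuous increasing chain of sets of cardinality at most $\mu$ with union $\delta$. Therefore $e_\delta[i]$ is closed below $\delta$ for a club of $i<\nu$. Likewise, for each $\alpha\in Q$ we have $e_\delta[i]\cap\alpha=e_\alpha[i]$ for a club of $i<\nu$. As $|Q|<\nu$, we may fix $i$ with $\mu\mik i<\nu$ in all these clubs. Put $B=e_\delta[i]$. Let $\rho$ be the order type of $B$, so that $\mu\mik\rho<\nu$, and let $\pi:\rho\to B$ be the increasing enumeration of $B$.

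The sets $\pi\big[g_\rho[\xi]\big]$, for $\xi<\mu$, form a continuous increasing chain of sets of cardinality at most $\lambda$ with union $B$. Since $B$ is closed below $\delta$ and $\mu=\lambda^+$ is regular, there is $\xi<\mu$ such that
\[ M_\delta=\pi\big[g_\rho[\xi]\big] \]
is closed below $\delta$. Choose $\alpha\in Q$ with $M_\delta\subseteq\alpha$. Then $e_\alpha[i]=B\cap\alpha$ is an initial segment of $B$ containing $M_\delta$. Consequently, $M_\delta$ is the image of $g_\rho[\xi]$ under the increasing enumeration of $e_\alpha[i]$. In particular, $M_\delta$ is determined by the quadruple $(\alpha,i,\rho,\xi)$.

Since $\alpha<\delta$, Fodor's lemma makes $\alpha$ constant on a stationary set of ordinals $\delta$. There are only $\nu$ possible triples $(i,\rho,\xi)$. So again $\theta$ many of the sets $M_\delta$ coincide.
\end{proof}


\section{Large relations}

\subsection{Definitions and statement of the main result}

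Throughout this section $\stra$ is a structure on a regular uncountable cardinal $\theta$, and $(M,S)$ is a reflecting pair for $\stra$. Recall that $h$ and $t_1,\dots,t_h$ are fixed.

\begin{defn} \label{d7}
Let $0\mik j\mik h$ and $\Psi\subseteq\theta^j$. A \emph{left realization} of $\Psi$ is an injective map $f$ from the set of left positions of $T_j$ into $\theta$ such that, for every $z\in Z_j$, the sequence
\[ \hat{f}(z)=\big(f(\lp_1(z)),\dots,f(\lp_j(z))\big) \]
belongs to $\Psi$. A \emph{right realization} of $\Psi$ is defined in the same way, using right positions.
\end{defn}

Our aim in this section is the following.

\begin{prop} \label{p8}
Let $\Psi\subseteq\theta^h$ be definable over $M$, and suppose that $(\delta_1,\dots,\delta_h)\in\Psi$ for some $\delta_1<\dots<\delta_h$ in $S$. Then $\Psi$ has a left realization and a right realization.
\end{prop}

The proof passes through a notion of largeness for subsets of $\theta^j$, defined by recursion on $j\mik h$. A subset of $\theta^0$ is \textit{large} if it contains the empty sequence. Let $j\meg 1$ and $\Psi\subseteq\theta^j=\theta^{j-1}\times\theta$, and write $t=t_j$. We define sets $\Psi^{(s)}\subseteq(\theta^{j-1})^s$ for $s=t,t-1,\dots,0$. First,
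\begin{equation} \label{e5}
(u_1,\dots,u_t)\in\Psi^{(t)} \Leftrightarrow \big\{y<\theta:(u_k,y)\in\Psi \text{ for all } k\in[t]\big\} \text{ is unbounded in } \theta.
\end{equation}
Then, for $s<t$,
\begin{equation} \label{e6}
(u_1,\dots,u_s)\in\Psi^{(s)} \Leftrightarrow \big\{u\in\theta^{j-1}:(u_1,\dots,u_s,u)\in\Psi^{(s+1)}\big\} \text{ is large}.
\end{equation}
We call $\Psi$ \textit{large} if $\Psi^{(0)}$ contains the empty sequence.

\begin{fact} \label{f9}
If $\Psi\subseteq\theta^j$ is definable over $M$, where $1\mik j\mik h$, then so is each $\Psi^{(s)}$.
\end{fact}
\begin{proof}
Unboundedness is expressible in $\stra$. By induction on $j$, formulas \eqref{e5} and \eqref{e6} convert a formula defining $\Psi$, possibly with further free variables, into formulas which define the sets $\Psi^{(s)}$ and express that $\Psi$ is large. No new parameters are introduced.
\end{proof}

\subsection{Reflection implies largeness}

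The next lemma is the only place where (R2) is used.

\begin{lem} \label{l10}
Let $0\mik j\mik h$ and let $\Psi\subseteq\theta^j$ be definable over $M$. If $(\delta_1,\dots,\delta_j)\in\Psi$ for some $\delta_1<\dots<\delta_j$ in $S$, then $\Psi$ is large.
\end{lem}
\begin{proof}
We argue by induction on $j$, the case $j=0$ being trivial. Let $j\meg 1$ and write $t=t_j$, $\delta=\delta_j$ and $v=(\delta_1,\dots,\delta_{j-1})$. The lemma is the case $s=0$ of the following claim.

\begin{claim} \label{c11}
Let $0\mik s\mik t$, and let $u_1,\dots,u_s\in M^{j-1}$ satisfy $(u_k,\delta)\in\Psi$ for $1\mik k\mik s$. Then $(u_1,\dots,u_s)\in\Psi^{(s)}$.
\end{claim}

We prove the claim by downward induction on $s$. If $s=t$, then the set in \eqref{e5} is definable over $M$ and contains $\delta$. If it were bounded, it would have a bound in $M$, which is impossible by (R1).

Let $s<t$ and assume the claim for $s+1$. By Fact \ref{f9}, the set
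\[ \Phi=\big\{u\in\theta^{j-1}:(u_1,\dots,u_s,u)\in\Psi^{(s+1)}\big\} \]
is definable over $M$. Hence so is
\[ A=\big\{(u,y)\in\Psi: u\notin\Phi\big\}. \]
The claim for $s+1$ says that there is no $u\in M^{j-1}$ with $(u,\delta)\in A$. By (R2), there is no such $u$ in $\delta^{j-1}$ either. But $v\in\delta^{j-1}$ and $(v,\delta)\in\Psi$, so $v\in\Phi$. The lemma for $j-1$ now shows that $\Phi$ is large. By \eqref{e6}, this means that $(u_1,\dots,u_s)\in\Psi^{(s)}$.
\end{proof}

\subsection{Largeness implies realizability}

The second lemma is purely combinatorial.

\begin{lem} \label{l12}
Let $0\mik j\mik h$, let $\Psi\subseteq\theta^j$ be large, and let $F\subseteq\theta$ be finite. Then $\Psi$ has a left realization whose range is disjoint from $F$.
\end{lem}
\begin{proof}
We use induction on $j$. For $j=0$ the empty map works. Let $j\meg 1$ and $t=t_j$.

The $<_{\lp}$-predecessors of a node $k^{\con}p$ of $T_j$ are the nodes beginning with some $k'<k$, together with the nodes $k^{\con}q$ with $q<_{\lp}p$. Thus the left position $\lp(k^{\con}p,z)$ carries exactly the same information as the sequence $(z^1,\dots,z^{k-1})$ together with the left position $\lp(p,z^k)$ of $T_{j-1}$. Similarly, $\lp(\varnothing,z)$ carries exactly the same information as $(z^1,\dots,z^t)$.

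By recursion on $k=1,\dots,t$ we choose, for every $(z^1,\dots,z^{k-1})\in (Z_{j-1})^{k-1}$, an injective map $f_{z^1,\dots,z^{k-1}}$ from the left positions of $T_{j-1}$ into $\theta\setminus F$. We require that all these maps have pairwise disjoint ranges and that, writing
\[ u_s=\hat{f}_{z^1,\dots,z^{s-1}}(z^s) \ \text{ for } 1\mik s\mik k, \]
we have
\begin{equation} \label{e7}
(u_1,\dots,u_k)\in\Psi^{(k)} \ \text{ for all } z^1,\dots,z^k\in Z_{j-1}.
\end{equation}
For $k=0$, condition \eqref{e7} says that $\Psi$ is large. Suppose that it holds for $k-1$, and treat the finitely many sequences $(z^1,\dots,z^{k-1})$ one at a time. For each of them, the set
\[ \big\{u\in\theta^{j-1}:(u_1,\dots,u_{k-1},u)\in\Psi^{(k)}\big\} \]
is large by \eqref{e6}. By the inductive hypothesis, it has a left realization which avoids $F$ and the finitely many ordinals used so far. We take this realization to be $f_{z^1,\dots,z^{k-1}}$. Then \eqref{e7} holds for $k$.

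By \eqref{e7} for $k=t$ and by \eqref{e5}, for every $(z^1,\dots,z^t)$ there are infinitely many $y$ such that $(u_k,y)\in\Psi$ for all $k\in[t]$. Choose one such ordinal $y_{z^1,\dots,z^t}$ for each sequence, so that these ordinals are distinct and lie outside $F$ and outside the ranges of all the maps above. Finally, define
\[ f\big(\lp(k^{\con}p,z)\big)=f_{z^1,\dots,z^{k-1}}\big(\lp(p,z^k)\big) \ \text{ and } \ f\big(\lp(\varnothing,z)\big)=y_{z^1,\dots,z^t}. \]
By the description of the left positions, $f$ is well defined and injective, and its range misses $F$. If $z\in Z_j$ and $k=z(\varnothing)$, then $p_i(z)=k^{\con}p_i(z^k)$ for $i<j$. Therefore $\hat{f}(z)=(u_k,y_{z^1,\dots,z^t})\in\Psi$.
\end{proof}

\subsection{Proof of Proposition \ref{p8}}

Lemmas \ref{l10} and \ref{l12} give a left realization $f$ of $\Psi$. To obtain a right realization we reflect the tree. A node of $T_h$ of rank $i$ has the form $p=(k_h,\dots,k_{i+1})$ with $k_m\in[t_m]$. Let $\tilde{p}$ be the node obtained by replacing each $k_m$ with $t_m+1-k_m$. For $z\in Z_h$ define $\tilde{z}\in Z_h$ by $\tilde{z}(\tilde{p})=t_i+1-z(p)$, where $i$ is the rank of $p$. Then $q<_{\rp}p$ if and only if $\tilde{q}<_{\lp}\tilde{p}$, and the path of $\tilde{z}$ is the reflection of the path of $z$. Hence the rule $g\big(\rp(p,z)\big)=f\big(\lp(\tilde{p},\tilde{z})\big)$ defines an injective map on the right positions, and $\hat{g}(z)=\hat{f}(\tilde{z})\in\Psi$ for every $z\in Z_h$. \qed


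\section{Proof of Theorem \ref{t3}}

Let $\theta_1=\lambda^*$ and $\theta_2=\theta_1^*=\kappa$. The set $\theta_1\times\theta_2$ has cardinality $\kappa$, so we may regard $c$ as a coloring of the finite sequences in $\theta_1\times\theta_2$. For $a=(a_1,\dots,a_n)\in\theta_1^n$ and $b=(b_1,\dots,b_n)\in\theta_2^n$ we write
\[ c(a;b)=c\big((a_1,b_1),\dots,(a_n,b_n)\big). \]
The second coordinates of the points $x_\xi$ are chosen before the first coordinates. The realizations are then constructed in the opposite order.

\subsection*{Step 1: the second coordinates}

Let $\stra_2$ be the structure on $\theta_2$ which has a constant for every element of $\theta_1$ and, for every $n\meg 1$ and $\gamma<\lambda$, the $2n$-ary relation
\[ \big\{(a,b)\in\theta_1^n\times\theta_2^n: c(a;b)=\gamma\big\}. \]
Its language has cardinality $\theta_1$. By Proposition \ref{p6}, it has a reflecting pair $(M_2,S_2)$. Because of the constants, $\theta_1\subseteq M_2$. Fix a strictly increasing sequence $(\beta_\xi)_{\xi<\lambda}$ in $S_2$.

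\subsection*{Step 2: the first coordinates}

Let $\stra_1$ be the structure on $\theta_1$ which has, for every $n\meg 1$, all $\xi_1<\dots<\xi_n<\lambda$ and every $\gamma<\lambda$, the $n$-ary relation
\[ \big\{a\in\theta_1^n: c\big(a;(\beta_{\xi_1},\dots,\beta_{\xi_n})\big)=\gamma\big\}. \]
Its language has cardinality $\lambda$. By Proposition \ref{p6}, it has a reflecting pair $(M_1,S_1)$. Fix a strictly increasing sequence $(\alpha_\xi)_{\xi<\lambda}$ in $S_1$ and put
\[ x_\xi=(\alpha_\xi,\beta_\xi) \ \text{ for } \xi<\lambda. \]

We show that this sequence is as required. So let $\xi_1<\dots<\xi_h<\lambda$ and $t_1,\dots,t_h$ be given. Write $\bar{\alpha}=(\alpha_{\xi_1},\dots,\alpha_{\xi_h})$, $\bar{\beta}=(\beta_{\xi_1},\dots,\beta_{\xi_h})$ and $\gamma=c(\bar{\alpha};\bar{\beta})$. Let $Z=Z_h$ be the set of selectors on the tree $T_h$ associated with $t_1,\dots,t_h$.

\subsection*{Step 3: a left realization in the first coordinate}

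The set
\[ \Psi_1=\big\{a\in\theta_1^h: c(a;\bar{\beta})=\gamma\big\} \]
is one of the relations of $\stra_1$, and it contains $\bar{\alpha}$. By Proposition \ref{p8}, it has a left realization $f$. Thus
\begin{equation} \label{e8}
c\big(\hat{f}(z);\bar{\beta}\big)=\gamma \ \text{ for every } z\in Z.
\end{equation}

\subsection*{Step 4: a right realization in the second coordinate}

Now consider
\[ \Psi_2=\big\{b\in\theta_2^h: c\big(\hat{f}(z);b\big)=\gamma \text{ for every } z\in Z\big\}. \]
The set $Z$ is finite, and the values of $f$ lie in $\theta_1\subseteq M_2$. Hence $\Psi_2$ is definable in $\stra_2$ over $M_2$. By \eqref{e8}, it contains $\bar{\beta}$. By Proposition \ref{p8}, it has a right realization $g$. In particular,
\begin{equation} \label{e9}
c\big(\hat{f}(z);\hat{g}(z)\big)=\gamma \ \text{ for every } z\in Z.
\end{equation}

\subsection*{Step 5: combining the two realizations}

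For $i\in[h]$ and $z\in Z$ define
\[ y_i(z)=\big(f(\lp_i(z)),\, g(\rp_i(z))\big)\in\theta_1\times\theta_2. \]
Property (c) is exactly \eqref{e9}. Since $f$ and $g$ are injective, Fact \ref{f4} shows that $y_i(z)=y_{i'}(z')$ if and only if $i=i'$ and $z'$ agrees with $z$ at every node other than $p_i(z)$. This gives (a). It also gives (b), because the node $p_i(z)$ has rank $i$, and so a selector can take exactly $t_i$ values there. \qed


\section{Proof of Theorems \ref{t1} and \ref{t2}}

Since $\aleph_0^{**}\mik\aleph_6$, and the restriction of an $\ee$-filling family to a subset is again $\ee$-filling, Theorem \ref{t1} follows from Theorem \ref{t2}. Let, then, $\lambda$ be as in Theorem \ref{t2}, and let $\fff$ be $\ee$-filling over $\kappa=\lambda^{**}$. Color each finite sequence in $\kappa$ by
\[ c(\eta_1,\dots,\eta_h)=\Big\{G\subseteq[h]:\{\eta_i:i\in G\}\in\fff\Big\}. \]
There are countably many colors. Let $(x_\xi)_{\xi<\lambda}$ be given by Theorem \ref{t3}, and put $X=\{x_\xi:\xi<\lambda\}$.

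The first step below is where Theorem \ref{t3} is used. The other two are standard arguments, going back to Kelley \cite{Ke}, Pt\'{a}k \cite{Pt} and, for uncountable $\lambda$, Argyros and Tsarpalias \cite{AT}. We give the details for completeness.

\subsection*{Step 1: from the counting measure to arbitrary weights}

\begin{lem} \label{l13}
Let $\xi_1<\dots<\xi_h<\lambda$, and let $w_1,\dots,w_h$ be positive integers. Then there is $G\subseteq[h]$ such that $\{x_{\xi_i}:i\in G\}\in\fff$ and
\[ \sum_{i\in G}w_i\meg\ee\sum_{i=1}^h w_i. \]
\end{lem}
\begin{proof}
Let $W=w_1\cdots w_h$ and $t_i=W/w_i$, and take $Z$ and $y_1,\dots,y_h$ as in Theorem \ref{t3}. Let $I_i$ be the range of $y_i$, and let $I=I_1\cup\dots\cup I_h$. By (a) and (b),
\[ |I|=\sum_{i=1}^h\frac{|Z|}{t_i}=\frac{|Z|}{W}\sum_{i=1}^h w_i. \]
Choose $J\subseteq I$ with $J\in\fff$ and $|J|\meg\ee|I|$. For $z\in Z$ put $G(z)=\{i\in[h]:y_i(z)\in J\}$. Using (a) and (b) again, we get
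\[ \sum_{z\in Z}\sum_{i\in G(z)}w_i=\sum_{i=1}^h w_it_i|J\cap I_i|=W|J|\meg\ee|Z|\sum_{i=1}^h w_i. \]
So for some $z\in Z$ the set $G=G(z)$ satisfies the required inequality. The set $\{y_i(z):i\in G\}$ is contained in $J$, and therefore belongs to $\fff$. By (c) and the definition of the coloring, $\{x_{\xi_i}:i\in G\}\in\fff$.
\end{proof}

\subsection*{Step 2: a measure on the homogeneous sets}

Let $K$ be the set of all homogeneous subsets of $X$. It is a nonempty compact subspace of $2^X$. For $\xi<\lambda$ let $E_\xi$ be the clopen set $\{H\in K:x_\xi\in H\}$. We claim that there is a Radon probability measure $m$ on $K$ with
\begin{equation} \label{e10}
m(E_\xi)\meg\ee \ \text{ for every } \xi<\lambda.
\end{equation}
Fix $\xi_1<\dots<\xi_h<\lambda$. By scaling and continuity, Lemma \ref{l13} holds for all nonnegative real weights. The minimax theorem then gives a probability measure on the finitely many members of $\fff$ contained in $\{x_{\xi_1},\dots,x_{\xi_h}\}$ under which each $E_{\xi_i}$ has measure at least $\ee$. So any finitely many of the conditions \eqref{e10} can be satisfied simultaneously. These conditions are weak$^*$ closed, and the claim follows from the weak$^*$ compactness of the set of Radon probability measures on $K$.

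\subsection*{Step 3: extracting a homogeneous set}

Suppose first that $\lambda=\aleph_0$. By \eqref{e10}, the set of points of $K$ lying in infinitely many $E_\xi$ has measure at least $\ee$. Any such point is an infinite homogeneous set.

Suppose next that $\lambda=\mu^+$, where $\mu^{\aleph_0}=\mu$. Let $\Sigma_\xi$ be the $\sigma$-algebra generated by $\{E_\eta:\eta<\xi\}$, and let $\varphi_\xi:K\to[0,1]$ be a $\Sigma_\xi$-measurable version of the conditional expectation of $\mathbf{1}_{E_\xi}$ given $\Sigma_\xi$. The function $\varphi_\xi$ is measurable with respect to countably many of the generators. So, if $\cf(\xi)=\omega_1$, it is $\Sigma_\zeta$-measurable for some $\zeta<\xi$. By Fodor's lemma, a single $\zeta<\lambda$ works for stationarily many $\xi$. There are at most $\mu^{\aleph_0}=\mu$ real-valued $\Sigma_\zeta$-measurable functions. Hence there are a set $Y\subseteq\lambda$ of cardinality $\lambda$ and a function $\varphi$ such that $\varphi_\xi=\varphi$ for every $\xi\in Y$.

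Let $\xi_1<\dots<\xi_n$ be in $Y$. The function $\varphi$ is $\Sigma_{\xi_i}$-measurable for every $i$. Conditioning successively on $\Sigma_{\xi_n},\dots,\Sigma_{\xi_1}$, we obtain
\[ m\Big(\bigcap_{i=1}^n E_{\xi_i}\Big)=\int\varphi^n\,dm\meg\Big(\int\varphi\,dm\Big)^n\meg\ee^n>0. \]
Some homogeneous set therefore contains $x_{\xi_1},\dots,x_{\xi_n}$, and so $\{x_{\xi_1},\dots,x_{\xi_n}\}\in\fff$. Thus $\{x_\xi:\xi\in Y\}$ is a homogeneous set of cardinality $\lambda$. \qed


\section{Comments}

\subsection{Ces\`{a}ro means}

By Mazur's theorem, a weakly null sequence has convex combinations of arbitrarily small norm. Schreier's example shows that these cannot always be taken to be arithmetic means. For families of cardinality $\aleph_6$ they can.

\begin{cor} \label{c14}
Let $(v_\alpha)_{\alpha<\aleph_6}$ be vectors in the unit ball of a real Banach space such that $(v_{\alpha_n})$ is weakly null for every sequence $(\alpha_n)$ of distinct indices. Then there is a sequence $(\alpha_n)$ of distinct indices such that
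\[ \lim_{N\to\infty}\Big\|\frac{1}{N}\sum_{n=1}^N v_{\alpha_n}\Big\|=0. \]
\end{cor}
\begin{proof}
Let $0<\ee\mik 1/2$ and let $C\subseteq\aleph_6$ be countable. We first show that there is a nonempty finite $I\subseteq\aleph_6\setminus C$ with $\|\sum_{\alpha\in I}v_\alpha\|<2\ee|I|$. Suppose not. Let $\fff$ consist of the finite sets $J\subseteq\aleph_6\setminus C$ for which some functional $v^*$ of norm at most $1$ satisfies $v^*(v_\alpha)\meg\ee$ for all $\alpha\in J$. Given $I$, choose such a functional with $v^*(\sum_{\alpha\in I}v_\alpha)\meg 2\ee|I|$. Then $v^*(v_\alpha)\meg\ee$ for at least $\ee|I|$ indices $\alpha\in I$. So $\fff$ is $\ee$-filling, and by Theorem \ref{t1} it has an infinite homogeneous set $H$. By weak$^*$ compactness, a single functional is at least $\ee$ on all $v_\alpha$ with $\alpha\in H$. This contradicts the hypothesis.

Repeating this $\omega_1$ times, we get uncountably many pairwise disjoint such sets outside any given countable set, and infinitely many of them have the same size. Hence there are countably infinite families $\mathcal{B}_1,\mathcal{B}_2,\dots$ of finite sets, all pairwise disjoint, such that every $I\in\mathcal{B}_n$ has a fixed size $k_n\meg 1$ and satisfies $\|\sum_{\alpha\in I}v_\alpha\|\mik k_n/n$.

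At stage $n$ we list, block by block, the elements of $m_n$ members of $\mathcal{B}_n$. Let $N_n$ be the number of terms listed by the end of this stage, with $N_0=0$. We choose $m_n$ so that $N_{n-1}+k_{n+1}\mik m_nk_n/n$. If $N_n\mik N<N_{n+1}$, then the first $N$ terms consist of complete blocks from $\mathcal{B}_n\cup\mathcal{B}_{n+1}$ and at most $N_{n-1}+k_{n+1}\mik N/n$ other terms. The sum of the corresponding vectors has norm at most $2N/n$.
\end{proof}

\subsection{The density hypothesis}

Linear density is the weakest growth condition for which Theorem \ref{t1} can be proved in ZFC. Indeed, let $f(n)=o(n)$ with $0<f(n)\mik n$. Fremlin constructed a compact hereditary family over $\mathfrak{c}$ such that every $n$-element set contains a member with at least $f(n)$ elements (\cite[Proposition 4B]{Fr}; see also \cite[Example 1]{DK}). Since $\mathfrak{c}$ may exceed $\aleph_6$, no sublinear function can replace $\ee n$ in Theorem \ref{t1}.

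\subsection{The cardinal}

We do not claim that $\aleph_6$ is optimal. The size of the cardinal enters only through Proposition \ref{p6}, and that proposition holds for $\lambda^{++}$ in place of $\lambda^*$ if Jensen's principle $\square_{\lambda^+}$ holds.

To see this, let $\mu=\lambda^+$, let $(C_\alpha)$ be a $\square_\mu$-sequence, and fix surjections $e_\beta:\mu\to\beta$ for $0<\beta<\mu^+$. Let $\delta<\mu^+$ have cofinality $\mu$. For each limit point $\alpha<\delta$ of $C_\delta$, let $B_\alpha$ be the union of the sets $e_\beta[\mathrm{otp}(C_\alpha)]$ over all nonzero $\beta\in C_\alpha=C_\delta\cap\alpha$. These sets form a continuous increasing chain of length $\mu$, consisting of sets of cardinality at most $\lambda$, with union $\delta$. So one of them is closed below $\delta$ in the sense of \eqref{e4}. Since $B_\alpha$ depends only on $\alpha$, Fodor's lemma finishes the argument.

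Consequently, $\aleph_6$ can be replaced by $\aleph_4$ in Theorem \ref{t1} if $\square_{\omega_1}$ and $\square_{\omega_3}$ hold. By \eqref{e1}, the same is true if $2^{\aleph_0}=\aleph_1$ and $2^{\aleph_2}=\aleph_3$. We do not know whether $P(\aleph_4,\aleph_0)$ is provable in ZFC, and our method does not apply below $\aleph_4$.


\begin{thebibliography}{99}

\bibitem{AT} S. Argyros and A. Tsarpalias, \textit{Calibers of compact spaces}, Trans. Amer. Math. Soc. 270 (1982), 149--162.

\bibitem{APR} A. Avil\'{e}s, G. Plebanek and J. Rodr\'{i}guez, \textit{The McShane integral in weakly compactly generated spaces}, J. Funct. Anal. 259 (2010), 2776--2792.

\bibitem{BCSTT} A. Basit, A. Chernikov, S. Starchenko, T. Tao and C.-M. Tran, \textit{Zarankiewicz's problem for semilinear hypergraphs}, Forum Math. Sigma 9 (2021), e59.

\bibitem{DK} P. Dodos and V. Kanellopoulos, \textit{On filling families of finite subsets of the Cantor set}, Math. Proc. Cambridge Philos. Soc. 145 (2008), 165--175.

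\bibitem{DKK} P. Dodos, V. Kanellopoulos and N. Karagiannis, \textit{A density version of the Halpern--L\"{a}uchli theorem}, Adv. Math. 244 (2013), 955--978.

\bibitem{DKT} P. Dodos, V. Kanellopoulos and K. Tyros, \textit{A density version of the Carlson--Simpson theorem}, J. Eur. Math. Soc. 16 (2014), 2097--2164.

\bibitem{Dz} M. D\v{z}amonja, \textit{Ramsey methods and the problem DU}, CRM Barcelona Publications 7 (2011), 1--12.

\bibitem{DP} M. D\v{z}amonja and G. Plebanek, \textit{Generalisations of $\ee$-density}, Acta Univ. Carolin. Math. Phys. 44 (2003), no. 2, 57--64.

\bibitem{EH} P. Erd\H{o}s and A. Hajnal, \textit{On chromatic number of graphs and set-systems}, Acta Math. Acad. Sci. Hungar. 17 (1966), 61--99.

\bibitem{Fr} D. H. Fremlin, \textit{Problem DU}, note, University of Essex, version of 30 September 2009.

\bibitem{Je} T. Jech, \textit{Set Theory}, third millennium edition, Springer, 2003.

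\bibitem{Ke} J. L. Kelley, \textit{Measures on Boolean algebras}, Pacific J. Math. 9 (1959), 1165--1177.

\bibitem{LP} D. Lascar and B. Poizat, \textit{An introduction to forking}, J. Symbolic Logic 44 (1979), 330--350.

\bibitem{LT} J. Lopez-Abad and S. Todorcevic, \textit{Positional graphs and conditional structure of weakly null sequences}, Adv. Math. 242 (2013), 163--186.

\bibitem{NR} J. Ne\v{s}et\v{r}il and V. R\"{o}dl, \textit{A short proof of the existence of highly chromatic hypergraphs without short cycles}, J. Combin. Theory Ser. B 27 (1979), 225--227.

\bibitem{Pt} V. Pt\'{a}k, \textit{A combinatorial lemma on the existence of convex means and its application to weak compactness}, Proc. Sympos. Pure Math. 7 (1963), 437--450.

\bibitem{Sh} S. Shelah, \textit{Reflecting stationary sets and successors of singular cardinals}, Arch. Math. Logic 31 (1991), 25--53.

\end{thebibliography}

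\end{document}
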